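# On the wave turbulence theory of 3D gravity waves: regularity and Hasselmann's law almost up to the kinetic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full three-dimensional gravity water waves system in infinite depth, on a large torus, with Gaussian data of amplitude $\epsilon$ and large total energy. Kinetic theory predicts that four-wave resonances reshape the spectrum on the time scale $\epsilon^{-4}$. We prove that for every small $\delta>0$, with overwhelming probability, the solution stays regular and close to a Gaussian field until time $\epsilon^{-4+\delta}$. We also prove that its spectrum changes at the rate given by Hasselmann's collision operator. The proof combines smoothing estimates on oriented Feynman diagrams, a cancellation for the response of the spectrum to slow modulations, and a stability argument in Lagrangian coordinates.

## 1. Introduction

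Hasselmann [Has] predicted that the spectrum of a random sea evolves by a four-wave kinetic equation. Such equations have been derived for the cubic Schrödinger equation, first below the kinetic time [CoG, DH1] and then at and beyond it [DH2, DH3, DH4]. For water waves the problem is quasilinear, and even the existence of solutions on the relevant time scale is an issue. The long-time results of Zheng [Zh] and of Ifrim, Pineau and Tataru [IPT] concern data of small total energy.

The closest earlier work is that of Deng, Ionescu and Pusateri [DIP1, DIP2]. For a one-dimensional interface they constructed random solutions of large energy until time $\epsilon^{-8/3+}$. For a two-dimensional interface, which is Hasselmann's setting, they indicated that their method stops at $\epsilon^{-2}$. In [DIP3] they proved that Hasselmann's equation is locally well posed, and described its derivation as open. Kinetic laws for one-dimensional models have been proved up to the power $2/3$ of the kinetic time [Va, VW, Lü].

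Here we treat the two-dimensional interface, up to any power of the kinetic time less than one.

### 1.1. The water waves equations

Let $\mathbb T=(\mathbb R/2\pi R\mathbb Z)^2$, and let $G(h)$ be the Dirichlet–Neumann operator of the domain $\{z<h(x)\}$. The system is
$$
\partial_th=G(h)\phi,\qquad \partial_t\phi=-h-\tfrac12|\nabla\phi|^2+\frac{(G(h)\phi+\nabla h\cdot\nabla\phi)^2}{2(1+|\nabla h|^2)}.\tag{1.1}
$$
We abbreviate it as $\partial_tU=F(U)$, with $U=(h,\phi)$. Its Hamiltonian is $H=\frac12\int(\phi\, G(h)\phi+h^2)$. We take $h$ and $\phi$ of mean zero, a property which is preserved. With $\omega(k)=|k|^{1/2}$ and $\mathbb Z_R^2=(\mathbb Z/R)^2$, we write
$$
u=\tfrac1{\sqrt2}\big(|D|^{-1/4}h+i|D|^{1/4}\phi\big)=\epsilon a,\qquad a(x)=\frac1{2\pi R}\sum_{k\in\mathbb Z_R^2\setminus\{0\}}a_ke^{ik\cdot x}.
$$

### 1.2. The random data problem and main result

Let $n\ge0$ be a Schwartz function, and let $g_k$ be independent standard complex Gaussians. We prescribe
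$$
a_k(0)=\sqrt{n(k)}\,g_k.\tag{1.2}
$$
Hasselmann's equation is $\partial_tn=\epsilon^4\mathcal K(n)$, where
$$
\mathcal K(n)(k)=4\pi\int_{\mathbb R^4}|\mathsf T|^2\,\mathcal N\,\delta_0(\Omega)\,dk_1dk_3,\qquad \mathcal N=n_1n_3(n+n_2)-nn_2(n_1+n_3).
$$
Here $k_2=k_1+k_3-k$, $n_j=n(k_j)$, and $\Omega=\omega(k)+\omega(k_2)-\omega(k_1)-\omega(k_3)$. The function $\mathsf T(k,k_1,k_2,k_3)$ is the four-wave coefficient of Zakharov and Krasitskii [Za, Kr], constructed in Proposition 2.1.

**Theorem 1.1.** *Fix $0<\delta\le1/10$, $A_0\ge12$ and an integer $N_0\ge10$. There is $c>0$ such that the following holds for all sufficiently small $\epsilon$, with*
$$
\epsilon^{-12}\le R\le\epsilon^{-A_0},\qquad T=\epsilon^{-4+\delta}.
$$
*On an event $\mathcal E$ of probability at least $1-e^{-\epsilon^{-c}}$, the problem (1.1)–(1.2) has a solution in $C^{N_0}([0,T]\times\mathbb T)$. For all $t\in[0,T]$ it has the following properties.*

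*(i) There is a deterministic real phase $\Theta(t,k)$ such that*
$$
\big\||D|^{1/4}u(t)\big\|_{W^{N_0,\infty}}\le\epsilon^{1-\delta},\qquad
\big\||D|^{1/4}\big(u(t)-e^{-i\Theta(t,D)}u(0)\big)\big\|_{W^{N_0,\infty}}\le\epsilon^{1+\delta/5}.
$$

*(ii) If $[k]$ denotes the point of $\mathbb Z_R^2$ nearest to $k$, and $a_0=0$, then*
$$
\int_{\mathbb R^2}|k|^{1/2}\Big|\mathbb E\big[\mathbf 1_{\mathcal E}|a_{[k]}(t)|^2\big]-n(k)-\epsilon^4t\,\mathcal K(n)(k)\Big|\,dk\le\epsilon^{5\delta/4}.
$$

### 1.3. Remarks

(1) *The kinetic law.* At $t=T$ the collision term has size $\epsilon^\delta$, so it dominates the error. The norm in (ii) is the $L^1$ norm of the energy spectrum.

(2) *The model.* The system (1.1) is neither truncated nor regularized. The data are Gaussian in the physical variables, and their energy is of order $\epsilon^2R^2$.

(3) *What is not proved.* We do not reach $t\approx\epsilon^{-4}$, so (ii) identifies the initial rate of the kinetic evolution and not the full evolution. The condition $R\ge\epsilon^{-12}$ places us in the large-box regime and is not optimized.

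### 1.4. Main ideas of the proof

- *Smoothing instead of counting.* Following [DIP2], we renormalize by a deterministic phase which depends on time and frequency. On our time scale this phase is far from linear in $t$, which makes counting resonances wasteful. We orient each diagram and bound it by a product of operator norms, in the spirit of [DNY]. Each norm is estimated by smoothing in the sense of Kato [Ka].

- *Slow modulations.* Interactions with a very small momentum transfer act as a slowly varying potential, and each of them costs $\epsilon^2T\gg1$. This cost is recovered either from the small volume of the transfers, or because the spectrum responds weakly to such a potential. For the leading diagrams the weak response is a cancellation, which extends that of irregular chains and vines in [DH2, DH3]. These diagrams correspond to the leading graphs of [LS] and the regular couples of [DH2]. We call them melonic, as in [DELRV].

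- *High frequencies.* We do not prove a high-order energy inequality. We show that the Lagrangian flow on the surface is close to a translation. In Lagrangian coordinates the linearized equation conserves wave action up to smoothing terms, by an adiabatic construction (compare [Ne, GW]). This gives a polynomial bound on the linearized flow, and a Nash–Moser iteration as in [La, TZ] produces the solution. Lü [Lü] also compares a quasilinear solution with a finite expansion, using two frequency scales.

### 1.5. Organization

Section 2 reduces the theorem to four propositions. Sections 3–5 bound the iterates. Section 6 constructs the approximate solution and computes its spectrum. Section 7 treats the remainder, and Section 8 constructs the normal form.

## 2. Preliminaries and strategy of the proof

### 2.1. Some notation

Let $C_0$ be a large absolute constant, and set
$$
\theta=\delta/C_0,\quad K=\epsilon^{-\theta},\quad r_0=\lceil20/\theta\rceil,\quad s_0=100r_0+N_0,\quad K_0=K^{1/(C_0s_0)},
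$$
$$
\kappa=T^{-1/4},\qquad\mu=\kappa^2.
$$
Large integers $M$ and $N$ are chosen afterwards, in this order. Implicit constants may depend on all the fixed parameters.

The letter $L$ denotes $K_0$ or $K$. In a term of order $j\le N$, the notation $X\preceq Y$ means $X\lesssim L^{C(j+1)}Y$ with $C$ absolute. This absorbs logarithms of $R$ and $T$.

The function $\chi$ is smooth and radial, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. We write $\chi_L$ for such a cutoff at a large multiple of $L$. A *bump* is a function $f(k/\rho)$, with $f$ supported in $1/4\le|k|\le4$ and bounded in $C^{10}$. The norm of $C^l([0,T]\times\mathbb T)$ is $|\cdot|_l$.

Unless a Euclidean domain is indicated, $\int dk$ means $R^{-2}\sum_{k\in\mathbb Z_R^2}$. The *Wiener norm* $\|m\|_S$ of a symbol is the least mass of a measure $\sigma$ such that $m=\int e^{i\sum y_j\cdot k_j}d\sigma(y)$ at the frequencies under consideration. Defining the $H^1$ norm of a multiplier by difference quotients, we have
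$$
\|m\|_S\lesssim(\log R)^{1/2}\|m\|_{H^1},\qquad\|m(\cdot+p)-m\|_{L^2}\lesssim|p|\,\|m\|_{H^1}.\tag{2.1}
$$

A form of degree $d$ is normalized as $R^{2-d}\sum m(k_1,\dots,k_d)\prod b_{k_j}^{\iota_j}$, summed over $\sum\iota_jk_j=0$, where $b^+=b$ and $b^-=\bar b$. It has $d$ *legs*, and so does an operator with $d-1$ arguments. Either is *admissible* if, for frequencies $O(L)$, its symbol is $\prod_j|k_j|^{1/4}$ times a function of Wiener norm $O(L^{Cd})$. An *observable* is defined in the same way, except that the factor $|k_j|^{1/4}$ is required only for the arguments.

We use Gaussian hypercontractivity [Ja]: a polynomial of degree $d$ in Gaussian variables satisfies $\|P\|_{L^p}\le(p-1)^{d/2}\|P\|_{L^2}$ for $p\ge2$.

### 2.2. Normal form reduction

Write $H=\sum_{d\ge2}H_d$, with $H_2=\sum\omega|u_k|^2$, and let $\lambda$ be a formal parameter.

**Proposition 2.1.** *There is a formal symplectic map $\mathcal T(b)=b+\sum_{d\ge3}\lambda^{d-2}A_d(b)$, where $A_d$ has $d$ legs, which takes $\sum\lambda^{d-2}H_d$ to $H_2+\sum_{d\ge4}\lambda^{d-2}Z_d$. The terms $H_d$, $Z_d$, $A_d$ for $d\ge3$, and the nonlinear terms of $\mathcal T^{-1}$, are admissible. Moreover*
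$$
Z_4=\frac1{2R^2}\sum_{k+k_2=k_1+k_3}\mathsf T\,\bar b_kb_{k_1}\bar b_{k_2}b_{k_3},
$$
*where $\mathsf T$ is symmetrized. It is a finite sum of terms, each having at most one inner frequency $q\in\{k-k_1,k-k_3,k+k_2\}$. After dyadic localization, with $k_0=k$, $|k_j|\lesssim L$ and $|q|\approx\rho$, each term has the form*
$$
\sum_\alpha c_\alpha\,\rho\, g_\alpha(q)\prod_{j=0}^3|k_j|^{1/4}f_{j\alpha}(k_j),\qquad\sum|c_\alpha|\lesssim L^C,\tag{2.2}
$$
*with bumps $g_\alpha$ and $f_{j\alpha}$. The factor $\rho g_\alpha$ is absent if there is no inner frequency.*

### 2.3. Renormalization and the iterates

Define $\mathsf T^s$ by multiplying each term that has an inner frequency by $\chi(q/\mu)$ and discarding the others. Set $\mathsf T^r=\mathsf T-\mathsf T^s$. By (2.2), $\mathsf T^r$ and $\mu^{-1}\mathsf T^s$ are admissible. Put
$$
\Gamma[\nu](k)=2\int\mathsf T^r(k,k,k',k')\nu(k')\,dk',\qquad
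\mathsf T^h=\Big(1-\chi\big(\tfrac{k-k_1}\mu\big)-\chi\big(\tfrac{k-k_3}\mu\big)\Big)\mathsf T^r.
$$

A *phase correction* is a real function $\varpi(t,k)$, continuous in $t$, such that for $|k|,\rho\le K^2$
$$
|\nabla^l_k\varpi|\le c_0|k|^{1/2-l}\quad(l\le2),\qquad\int_{\{k\in\mathbb R^2:\ \rho\le|k|\le2\rho\}}|\nabla_k^3\varpi|\,dk\le\rho^{-1/2}.\tag{2.3}
$$
Here $c_0$ is a small absolute constant. Set $\Theta(t,k)=\int_0^t(\omega+\varpi)\,ds$.

Let $\mathfrak n\ge0$ be supported in $|k|\le2L$ and bounded in $C^1$. Let $a^{\rm in}$ be the Gaussian field with spectrum $\mathfrak n$. Define $b=\sum\lambda^jb_j$ recursively by
$$
i\partial_tb=(\omega+\varpi)b+\sum_{d\ge4}\lambda^{d-2}\partial_{\bar b}Z_d(b)-\lambda^2\Gamma\big[\mathbb E|b_k|^2\big]b,\qquad b(0)=\mathcal T^{-1}(a^{\rm in}).\tag{2.4}
$$
Each $b_j$ is a polynomial in the Gaussians, with frequencies $O(L)$. Write $\mathbb E|b_k|^2=\sum\lambda^j\nu_j(t,k)$. By parity, $\nu_j=0$ for odd $j$.

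**Proposition 2.2.** *Uniformly for $t\le T$ and $j\le N$, the following hold.*

*(i) $\mathbb E\big||D|^{1/4}b_j(t,x)\big|^2\preceq\kappa^{-2j}$.*

*(ii) Let $\mathcal O$ be an $l$-linear observable, $l\in\{2,3\}$, and write $\mathcal O(b)=\sum\lambda^j\mathcal O_j$. For every interval $I\subset[0,T]$ and every deterministic path $y$,*
$$
\mathbb E\Big|\int_I(\mathcal O_j-\mathbb E\mathcal O_j)(t,y(t))\,dt\Big|^2\preceq|I|\,\kappa^{-2(j+l-2)}.
$$

*(iii) We have $\int|k|^{1/2}\big(\kappa^2|\nu_2|+\kappa^4|\nu_4-\nu_4^*|\big)dk\preceq\mu$, where*
$$
\nu_4^*=2\int|\mathsf T^h|^2\mathcal N\,\Big|\int_0^te^{i\Phi(s)}ds\Big|^2dk_1dk_3.
$$
*Here $\mathcal N$ is formed from $\mathfrak n$, and $\Phi=\Theta(k)+\Theta(k_2)-\Theta(k_1)-\Theta(k_3)$.*

### 2.4. The approximate solution and its stability

Let $B=(G(h)\phi+\nabla h\cdot\nabla\phi)/(1+|\nabla h|^2)$ and $V=\nabla\phi-B\nabla h$ be the vertical and horizontal velocities at the surface. Let $U_{\rm in}$ be the data (1.2). The symbol $\dagger$ denotes the adjoint for the symplectic form $\int(h\phi'-\phi h')$.

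**Proposition 2.3.** *Given $M$, on an event of probability at least $1-e^{-\epsilon^{-c}}$ there is a smooth $U_{\rm app}$ with the following properties.*

*(a) $|\partial_tU_{\rm app}-F(U_{\rm app})|_{2s_0}+|U_{\rm app}(0)-U_{\rm in}|_{2s_0}\le\epsilon^M$. The associated functions $h$, $|D|^{1/2}\phi$, $V$, $B$ are $O(\epsilon K)$ in $C^{30s_0}$.*

*(b) Every vector field $V$ with $|V-V_{\rm app}|_{10r_0}\le\epsilon^4$ has a flow, $\partial_tX=V(t,X)$, with*
$$
|\nabla X-I|_{5r_0}+|\partial_tX|_{5r_0}\le\epsilon^{\delta/4}.
$$
*The diffeomorphism $X(0)$ does not depend on $V$, and $X(0)-\mathrm{id}$ is bounded in $C^{30s_0}$.*

*(c) There are real-linear operators $\mathcal J(t)$ on mean-zero pairs, involving only frequencies at most $2K$, such that*
$$
\|\mathcal J\|\le\epsilon^{-C_1},\qquad\|(\partial_t-F'(U_{\rm app}))\mathcal J\|_{L^2\to H^1}+\|P_{\le K/2}(\mathcal J\mathcal J^\dagger-1)\|\le\epsilon^M.
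$$
*The constant $C_1$ depends only on $A_0$.*

*(d) $U_{\rm app}$ satisfies the conclusions of Theorem 1.1, with the right-hand sides halved.*

**Proposition 2.4.** *If $M$ is large enough, then (a)–(c) imply that (1.1)–(1.2) has a solution with $|U-U_{\rm app}|_{s_0}\le\epsilon^{10}$.*

Theorem 1.1 follows from Propositions 2.3 and 2.4.

## 3. Dispersion and smoothing

Let $\mathsf U(t,s)=e^{-i(\Theta(t,D)-\Theta(s,D))}$ and $\tau=|t-s|$. Let $\bar\omega$ be the average of $\omega+\varpi$ between $s$ and $t$.

**Lemma 3.1.** *(i) The kernel of $\mathsf U(t,s)\chi_L$ is $\preceq\langle\tau\rangle^{-1}$. This remains true, after a smooth cutoff to $|k|\gg\mu$, if $\omega+\varpi$ is evaluated at $k+P(t')$ at each time $t'$, where $|P|\lesssim\mu$.*

*(ii) Uniformly in $p$,*
$$
\Big|\int e^{i\tau(\bar\omega(k)+\bar\omega(p-k))}\chi_L(k)\chi_L(p-k)\,dk\Big|\preceq\langle\tau\rangle^{-1},
$$
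$$
\Big|\int e^{i\tau(\bar\omega(k)-\bar\omega(k-p))}\chi_L(k)\chi_L(k-p)\,dk\Big|\preceq\langle\tau p\rangle^{-1}.
$$

*Proof.* Assume $\tau\ge1$. At distance $|x|\ge T^2$ from the origin, summation by parts bounds the kernel in (i) by $L^CT/|x|$. In all other cases we replace sums by integrals, with an error $\preceq T^2/R\le T^{-1}$.

One integration by parts gives, for $\beta\ge0$,
$$
\Big|\int_{\mathbb R^2}e^{i\tau\varphi}f\Big|\lesssim\int_{\mathbb R^2}\frac{|f|(\beta+\tau^{-1}|\nabla^2\varphi|)}{|\nabla\varphi|^2+\beta}+\frac{|\nabla f|}{\tau(|\nabla\varphi|^2+\beta)^{1/2}}.\tag{3.1}
$$
We also have
$$
|\nabla\bar\omega(k)-\nabla\bar\omega(k')|\gtrsim|k-k'|\max(|k|,|k'|)^{-1}\min(|k|,|k'|)^{-1/2},\tag{3.2}
$$
since this holds for $\omega$ and $c_0$ is small.

For (i), localize to $|k|\approx\rho$, and let $k_*$ minimize $|\nabla\varphi|$ there. Then $|\nabla\varphi|\gtrsim\rho^{-3/2}|k-k_*|$ and $|\nabla^2\varphi|\lesssim\rho^{-3/2}$. With $\beta=1/\tau$, (3.1) gives $\tau^{-1}(\rho^{3/2}+\rho^3)$ up to a logarithm, and this is summable. The shifted phases satisfy the same derivative bounds when $|k|\gg\mu$.

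For (ii), let $\rho$ be the dyadic size of the smaller frequency. If $\rho\ll|p|$, then $|\nabla\varphi|\gtrsim\rho^{-1/2}$ and the contribution is $O(\tau^{-1}\rho^{3/2})$. Otherwise the first phase satisfies $|\nabla\varphi|\gtrsim\rho^{-3/2}|2k-p|$, and we argue as in (i). The second satisfies $|\nabla\varphi|\gtrsim\rho^{-3/2}|p|$, and (2.3) gives $\int|\nabla^2\varphi|\lesssim|p|\rho^{-1/2}$ on the region. With $\beta=0$ its contribution is $O(\rho^{5/2}/(\tau|p|))$. ∎

A *side* is a list of signed frequencies $(\iota_j,k_j)_{j\le l}$ whose *momentum* $p=\sum\iota_jk_j$ is prescribed. It is a *neutral pair* if $l=2$ and $\iota_1=-\iota_2$. It is *good* if $l\ge2$ and it is not a neutral pair. Define
$$
\ell(t)\Psi=\int e^{-i\sum\iota_j\Theta(t,k_j)}\Psi\prod_j\chi_L(k_j)\,dk_1\cdots dk_{l-1}.
$$
Clearly $|\ell(t)\Psi|\preceq\|\Psi\|_{L^2}$.

**Lemma 3.2.** *For a good side, $\|\ell\Psi\|_{L^2[0,T]}\preceq\|\Psi\|_{L^2}$. For $l=3$ this remains true after inserting a weight $(|k_3-k_*|+\mu)^{-1/2}$, uniformly in $k_*$. For a neutral pair, $\|\ell\Psi\|_{L^2[0,T]}\preceq|p|^{-1/2}\|\Psi\|_{L^2}$.*

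*Proof.* Apply Schur's test to $\ell(t)\ell(s)^*$. For $l=2$ use Lemma 3.1(ii). For $l\ge3$ this quantity is a Fourier coefficient of a product of $l$ kernels. Estimate two of them in $L^2$ and the others by Lemma 3.1(i), obtaining $\langle\tau\rangle^{-1}$. The squared weight has $L^2$ norm $\preceq1$, so it can be included in one of the two $L^2$ factors. ∎

## 4. Diagrams: proof of Proposition 2.2

We estimate $\kappa^jb_j$, which amounts to setting $\lambda=\kappa$. Recall that $T=\kappa^{-4}$. We argue by induction on $j$.

### 4.1. The expansion

Write each $Z_d$ as a sum of monomials with numbered legs. The form with symbol $\mathsf T^r$ is the sum of a *hard* form, with symbol $\mathsf T^h$, and a *soft* form, with symbol $2\chi((k-k_1)/\mu)\mathsf T^r$. Both are admissible.

The Duhamel and Wick formulas express $\int|k|^{1/2}\varphi(k)\,\mathbb E[b_{i,k}\overline{b_{i',k}}]\,dk$, for $|\varphi|\le1$, as a finite sum over connected graphs. These have three kinds of vertices:

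- a *root* with two legs, at time $t$;
- *interaction vertices*, whose times are integrated over $[0,T]$;
- *initial vertices* at time $0$, which come from $\mathcal T^{-1}$.

Every vertex except the root has one *output* leg. All other legs are *inputs*.

An edge joins two legs of opposite signs. Let $t'$ be the time at its $b$ end and $s'$ the time at its $\bar b$ end. If it joins two inputs, it carries $\mathsf U(t',s')\mathfrak n(D)$. If it joins an input to an output, it carries $-i\mathbf 1_{t'>s'}\mathsf U(t',s')$ or $i\mathbf 1_{t'<s'}\mathsf U(t',s')$, with $\mp i$ omitted for initial vertices.

Momentum is conserved at the vertices, and each free frequency is integrated with $\int dk$. All frequencies are $O(L)$, so cutoffs $\chi_L$ may be inserted freely. We number the vertices in all possible ways and divide by the number of ways, so that no symmetry factors arise below.

A *tadpole* is a neutral pair of inputs at an interaction vertex whose two subtrees have their leaves paired among themselves. The last term of (2.4) removes exactly the diagrams with a tadpole at a hard or soft vertex.

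At any other interaction vertex, summing over the two subtrees of a tadpole produces a coefficient $\kappa^i\nu_i$ of lower order. By induction it is $\preceq1$ in $L^1(|k|^{1/2}dk)$. We absorb it into the symbol. The result is again a Hamiltonian monomial, with symbol
$$
\prod_j|k_j|^{1/4}\int c(t,y)e^{i\sum y_j\cdot k_j}d\sigma(y),\qquad|c|\le1,\quad\|\sigma\|\preceq1.\tag{4.1}
$$
A tadpole uses up two legs, so the loss of powers of $L$ remains linear in the order. A vertex with a single leg vanishes. From now on there are no tadpoles.

Each vertex other than the root carries a factor $\kappa^w$, and $w$ has the parity of its degree.

- Hard and soft vertices have $w=2$.
- Vertices from $Z_5$ have $w=3$, and degree $3$ or $5$.
- All other interaction vertices, including those from $\mathsf T^s$, have $w\ge4$.
- Initial vertices have $w=\deg-2\ge1$.

### 4.2. Splitting into clusters

First cut every soft vertex into its pairs $(k,k_1)$ and $(k_2,k_3)$. Decompose the resulting graph into *blocks*: bridges, loops, and maximal 2-connected subgraphs. The legs of a vertex that lie in one block form a *group*. The momentum of a group is a sum of momenta of soft pairs, so it is $O(\mu)$. Next, at each interaction vertex, detach every group which is a neutral pair.

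The vertices of the final graph are called *pieces*, and its components are called *clusters*. An interaction vertex is *frozen* if it has been divided or consists of one neutral pair. Otherwise it is *active*. The momenta of the pieces of frozen vertices are called *transfers*.

A piece without an output is an *end*. A piece which has an output and is a neutral pair is a *kick*. Kicks and active hard vertices are *regular*. All other pieces with an output are *irregular*.

Following outputs from any piece leads to an end of its cluster. Thus each cluster $\mathcal C$ has $e(\mathcal C)\ge1$ ends.

Consider the bipartite graph of clusters and frozen vertices, whose edges are the pieces of the frozen vertices. Each frozen vertex has exactly one piece which is not an end, and the root is an end. Hence the cycle rank of this graph is $\sum_{\mathcal C}(e(\mathcal C)-1)$. This is the number of free transfers, and each ranges over a set of measure $O(\mu^2)$.

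Fix the transfers, and fix the times and the parameters $y$ in (4.1) of the frozen vertices. The diagram then factors into cluster values $\mathcal V(\mathcal C)$. These include the factors $\kappa^w$ of the active and initial vertices. Integrating the fixed variables contributes at most
$$
\prod_{v\text{ frozen}}\kappa^{w(v)-4}\prod_{\mathcal C}\mu^{2(e(\mathcal C)-1)}.\tag{4.2}
$$

### 4.3. Estimates for one cluster

We use the following theorem [LEC]. If $s\ne s'$ are vertices of a 2-connected graph, the vertices can be ordered so that $s$ is first, $s'$ is last, and every other vertex has an earlier and a later neighbor.

**Lemma 4.1.** *Every cluster satisfies $|\mathcal V|\preceq1$. Among its irregular active or initial vertices, we may in addition gain either $\kappa^2$ from one of even degree, or $\kappa$ from each of at most two of odd degree.*

*Proof.* **Step 1: orientation.** Choose any piece as the *source*. Orient the bridges away from it. In each other block, start at the piece nearest to the source and finish at a *sink*, which is an auxiliary two-valent vertex placed on an edge. Orient the block by [LEC]. The resulting orientation is acyclic.

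In a block that is not a bridge, the legs of a piece form an entering side and a leaving side, one of which may be empty. A bridge has a fixed frequency $k=O(\mu)$. We assign its factor $|k|^{1/2}\lesssim\kappa$ to the piece that it leaves.

**Step 2: a product of norms.** Outside an arbitrarily thin polynomial neighborhood of the diagonal, $\mathbf 1_{s<t}$ is a sum of $O(\log(1/\epsilon))$ functions $\sum_I\mathbf 1_{I^-}(s)\mathbf 1_{I^+}(t)$. Here $I$ runs over the dyadic intervals of one length, and $I^\pm$ are its halves. Each such function is an average, over random signs, of products $c(s)c'(t)$ with $|c|,|c'|\le1$. The neighborhood contributes negligibly. We may therefore integrate the active times independently.

Treat the pieces in an order compatible with the orientation. After each step, the partial integral is a function of the frequencies on the edges from treated to untreated pieces. Treating a piece $v$ applies an operator from $L^2$ of its entering sides to $L^2$ of its leaving sides. The other variables are parameters. Let $\|v\|$ be the supremum of its norm over the momenta of the sides. Then
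$$
|\mathcal V|\preceq\prod_v\|v\|.\tag{4.3}
$$

**Step 3: the individual norms.** A piece that is not active has norm $\preceq1$, with the additional factor $\kappa^w$ if it is initial.

By (4.1), an active vertex is a superposition of time integrals of tensor products of the functionals $\ell(t)$ and their adjoints. If $\beta$ bridges leave it, then
$$
\|v\|\preceq\kappa^{w-4+\beta}\ \text{ always},\qquad\|v\|\preceq\kappa^{w-2}\ \text{ if it has a good side}.\tag{4.4}
$$
The second bound follows from Lemma 3.2 and Cauchy–Schwarz in time.

It remains to consider $w\in\{2,3\}$ with no good side. Apart from the group in the block towards the source, all groups of $v$ are leaving, and none is a neutral pair. These groups must therefore be bridges.

Let $w=3$. By (4.4) we may assume $\beta=0$. Then $v$ has degree $3$, and its sides are a single leg of frequency $k$ and a neutral pair of momentum $\pm k$. Hence
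$$
\|v\|\preceq\kappa^3T^{1/2}|k|^{1/4}\min(T^{1/2},|k|^{-1/2})\le1.
$$

Let $w=2$. We may assume $\beta\le1$. The sides are two neutral pairs if $\beta=0$, and a neutral pair and a single leg if $\beta=1$. Let $p$ be the momentum of a pair.

- If $|p|\ge\mu$, Lemma 3.2 gives $\kappa^2|p|^{-1}$ and $\kappa^3T^{1/2}|p|^{-1/2}$, respectively.
- If $|p|\le\mu$, then $\mathsf T^h$ vanishes unless the frequencies of the pair are within $O(\mu)$ of the frequency of another leg. Schur's test gives $\kappa^2T\mu^2$ and $\kappa^3T\mu$, respectively.

All these quantities are at most $1$. When $\beta=0$ we have shown that
$$
\|v\|\preceq\kappa^2(|p|+\mu)^{-1}.\tag{4.5}
$$

**Step 4: gains.** An initial vertex supplies the gain through its factor $\kappa^w$. If an active vertex is chosen as the source, it has a good side or $\beta\ge2$. Its norm is then $\preceq\kappa^{w-2}$.

A second active vertex, of odd degree, can be made the sink of its block towards the source. If that block is a bridge, no change is needed. Again it has a good side or $\beta\ge2$, so its norm is $\preceq\kappa^{w-2}$. Since $w\ge3$ has the parity of the degree, the lemma follows. ∎

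A cluster is *quartic* if it has exactly one end, this end is a neutral pair, and all its other pieces are regular.

Such a cluster consists of one block. Indeed, all its pieces are neutral, so every group is neutral. A hard vertex with two groups would therefore have been divided.

Two quartic clusters are *equivalent* if they differ only in the positions of the kicks. A kick may be placed anywhere on an edge, on either side of a pairing, with the appropriate leg as its output.

The following lemma is proved in Section 5, where the term *melonic* is defined. This property is shared by equivalent clusters.

**Lemma 4.2.** *A quartic cluster that is not melonic satisfies $|\mathcal V|\preceq\mu$. For a melonic cluster with at least one kick, the sum of $\mathcal V$ over its equivalence class is $\preceq\mu$.*

Moving a kick, together with the rest of its vertex and the subtrees below it, gives another diagram of the expansion. The tree structure remains valid because every piece of the cluster descends from its end. The cluster stays 2-connected, so the move creates no tadpole and changes no other cluster. We may therefore sum over equivalence classes independently in all the melonic clusters.

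### 4.4. Summation

Give each end a *credit*: $\mu$ if it has two legs, $\kappa$ if it has an odd number of legs, and $1$ otherwise.

For a frozen vertex, multiply its factor $\kappa^{w-4}$ in (4.2) by the credits of its ends. The result is at most $1$. Indeed, if $w=2$ there is an end with two legs. If $w=3$ there is an odd end or an end with two legs.

If the output piece of this vertex is irregular, the vertex has an end which is a neutral pair. The product is then at most $\kappa^{w-2}$. We pass this surplus to the cluster of the output piece. Thus the gains in Lemma 4.1 are available for all irregular pieces.

We now check that each cluster supplies the credits of its ends.

- If $e\ge2$, then $\mu^{2(e-1)}\le\mu^e$ suffices.
- If $e=1$ and the end is odd, there is another piece of odd degree. It is irregular and supplies $\kappa$.
- If $e=1$, the end has two legs, and there is an irregular piece, then there is an even irregular piece or there are two odd ones. They supply $\kappa^2=\mu$.
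- If $e=1$, the end has two legs, and all other pieces are regular, then the end is neutral and the cluster is quartic. Lemma 4.2 supplies $\mu$, unless the cluster is melonic and has no kick.

In the exceptional case the cluster is attached to nothing except its end. Since there are no tadpoles, it is the whole diagram.

*Proof of (i).* The credit of the root is not needed, so we do not move kicks in its cluster. The other moves preserve the orders of the two trees. The sum of the diagrams is therefore $\preceq1$.

*Proof of (iii).* We sum over the orders of the two trees and collect the credit of the root as well. Up to an error $\preceq\mu$, only melonic diagrams consisting of the root and hard vertices remain. There are none of order $2$.

Those of order $4$ are the contractions without tadpoles of two hard vertices. The square of the first iterate gives the term $2\mathfrak n_1\mathfrak n_2\mathfrak n_3$. The second iterate, paired with the zeroth, gives $2\mathfrak n\mathfrak n_1\mathfrak n_3-2\mathfrak n\mathfrak n_2(\mathfrak n_1+\mathfrak n_3)$. Each is multiplied by $|\mathsf T^h|^2|\int_0^te^{i\Phi}|^2$, so their sum is $\nu_4^*$. Finally, take the supremum over $\varphi$.

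*Proof of (ii).* The covariance is a sum over connected diagrams with two roots, each with $l$ inputs and a time in $I$. They have a common momentum $q$, which is integrated.

For $|q|\le C\mu$, regard the roots as the two ends of one frozen vertex. The number of free transfers is unchanged in form. Collecting both credits gives
$$
|I|^2\kappa^{8-2l}\le|I|\kappa^{4-2l}.
$$

For $|q|>C\mu$, with $C$ large, join the roots by an extra edge of frequency $q$ before splitting. This edge cannot be a bridge. Take one root as the source, and the other as the sink of the block containing the extra edge.

Each root then has a side consisting of the extra edge and at least one further leg. For this side, $\ell(t)\ell(s)^*$ is a product of kernels from Lemma 3.1(i), evaluated at $\pm(y(t)-y(s))$, times a unimodular factor. So Lemma 3.2 applies to it, and each root has norm $\preceq|I|^{1/2}$. Their cluster also receives a volume $\mu^2$ for each of its other ends, which supplies the credits of those ends. The total is $\preceq|I|$. ∎

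## 5. Quartic clusters: proof of Lemma 4.2

Suppress the two-valent pieces of a quartic cluster. The result is a circle, or a 2-connected 4-regular multigraph $\mathcal G$ without loops.

A *melonic line* is defined recursively. A single edge is a melonic line. Given five melonic lines, join two vertices by three of them, and attach the remaining two as the outer lines. Melonic lines are stable under concatenation and under substitution for an edge.

The cluster is *melonic* if it is a circle, or if cutting $\mathcal G$ at any edge gives a melonic line.

### 5.1. Clusters that are not melonic

An *ordering* of $\mathcal G$ is a linear order of its vertices, together with an edge joining the last vertex to the first. We count this edge as leaving the last vertex and entering the first. Every vertex must have an entering and a leaving edge. By [LEC], every edge is the distinguished edge of some ordering. Each vertex has type $1|3$, $2|2$ or $3|1$, according to its numbers of entering and leaving edges.

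**Lemma 5.1.** *If $\mathcal G$ is not melonic, it has an ordering with a vertex of type $2|2$.*

*Proof.* We use induction on the number of vertices. The graph with two vertices is melonic.

Suppose that $\mathcal G$ has a cut with two edges. Close each part by a new edge. One of the two smaller graphs is not melonic, since otherwise $\mathcal G$ would be. Take the ordering of that graph given by induction, and insert an ordering of the other along its new edge.

Otherwise every edge cut has at least four edges, so there is no triple edge. Suppose that $v,v'$ are joined by a double edge. The rest of the graph is connected, so contracting $v,v'$ gives a 2-connected graph. Order it starting from the contracted vertex, with the distinguished edge at $v$. Placing $v$ first and $v'$ second makes $v'$ of type $2|2$.

Finally, suppose that $\mathcal G$ is simple, and take an ordering with no vertex of type $2|2$. Keeping the orientation, minimize the sum of the positions of the vertices of type $3|1$. Some vertex $v$ of type $1|3$ is immediately followed by a vertex $v'$ of type $3|1$. They are adjacent, by minimality. Since $\mathcal G$ is simple, $v$ is not first and $v'$ is not last. Exchanging them makes both of type $2|2$. ∎

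Use this ordering in (4.3), placing an auxiliary source and sink on the distinguished edge. By (4.5), a vertex of type $2|2$ is $\kappa^2$ times an operator of norm $\preceq1$, multiplied on each side by the weight $(|p|+\mu)^{-1/2}$. By Lemma 3.2 this also holds when its pairs are not neutral.

Move the entering weight of the first such vertex backwards through the ordering. At each stage, $p$ is a constant plus the total momentum flowing along a nonempty set of edges that cross the current cut. The weight passes through a vertex if all or none of its leaving edges belong to this set.

Otherwise the vertex is of type $1|3$ or is the source. Since the entering momentum is fixed, the weight is then a function $(|k-k_*|+\mu)^{-1/2}$ of one leaving frequency. It is absorbed by Lemma 3.2 in the first case, and by its $L^2$ norm in the second.

In the same way, absorb the leaving weight of the last vertex of type $2|2$ at a later vertex. Each absorption saves $\mu^{1/2}$ relative to the bound $\|v\|\preceq1$. Hence $|\mathcal V|\preceq\mu$.

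### 5.2. The cancellation for melonic clusters

The kicks occur at fixed times $s_i$. They act by operators $W_i=e^{ip_i\cdot x}w_i(D)$, with $|p_i|\lesssim\mu$ and $\|w_i\|_S\preceq1$. Because they come from Hamiltonian monomials, the two choices of output insert $-iW_i$ in forward propagation and $+iW_i$ in backward propagation.

Introduce commuting variables $z_i$ with $z_i^2=0$. For $t\ge s$, let $\mathcal U(t,s)$ be the evolution $\mathsf U$, interrupted at the times $s_i$ by the factors $1-iz_iW_i$. Put $\mathcal U(s,t)=\mathcal U(t,s)^{-1}$, so that the group law holds.

The sum over the equivalence class is the coefficient of $\prod z_i$ in the diagram without kicks, after the replacements
$$
\mathsf U(t,s)\to\mathcal U(t,s),\qquad\mathsf U(t,s)\mathfrak n\to\mathcal U(t,0)\,\mathfrak n\,\mathcal U(0,s).
$$
Every coefficient of the operators below has the form $e^{iP\cdot x}m(D)$. Let $\|\cdot\|_2$ and $\|\cdot\|_\infty$ denote the sums of the $L^2$ and $L^\infty$ norms of these symbols.

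We claim that every melonic line satisfies
$$
\mathcal L(t,s)=\mathcal U(t,s)m(t,s,D)+E(t,s),\qquad\|m\|_{H^1}+\|E\|_\infty\preceq1,\quad\|E\|_2\preceq\mu,\tag{5.1}
$$
where $m$ does not depend on the $z_i$.

This proves the lemma. Cutting the cluster at its end gives a line $\mathcal L(t,t)$. Since $\mathcal U(t,t)=1$, the coefficient of $\prod z_i$ comes only from $E$. Its integral against the symbol of the end is $\preceq\mu$.

We prove (5.1) by induction. By (2.1),
$$
\|[\mathcal U(t,s),m(D)]\|_2\preceq\mu\|m\|_{H^1}.\tag{5.2}
$$
This gives (5.1) for a single edge. For the induction step we consider
$$
\mathcal L(t,s)=\kappa^4\iint\mathcal L_4(t,t')\,\mathcal M(t',s')\,\mathcal L_5(s',s)\,dt'ds',\tag{5.3}
$$
where $\mathcal M$ consists of two hard vertices joined by $\mathcal L_1,\mathcal L_2,\mathcal L_3$. Put $\tau=|t'-s'|$.

**Step 1: size of $\mathcal M$.** By (4.1), the kernel of $\mathcal M$ is a superposition of pointwise products of three kernels, up to multipliers of bounded Wiener norm. To bound $\|\mathcal M\|_2$, put two kernels in $L^\infty$ and one in $L^2$. To bound $\|\mathcal M\|_\infty$, put one in $L^\infty$ and two in $L^2$.

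Move the part of $\mathcal Um$ with $|k|\lesssim\mu$ into $E$. The main term then has kernel $\preceq\langle\tau\rangle^{-1}$, by Lemma 3.1(i) and (2.1). The error has kernel $\preceq\mu$. Therefore
$$
\|\mathcal M\|_\infty\preceq\langle\tau\rangle^{-1}+\mu^3.
$$
The term of $\mathcal M$ with three main terms has $\|\cdot\|_2\preceq\langle\tau\rangle^{-2}$. Every other term has $\|\cdot\|_2\preceq\mu(\langle\tau\rangle^{-1}+\mu)^2$.

**Step 2: the main term.** Form the same expression with the lines $\mathsf Um_j$, and with $\mathsf T^r$ in place of $\mathsf T^h$. Write it as $\mathsf U(t',s')\Sigma(t',s',D)$. As in Step 1,
$$
\|\Sigma\|_{L^2}\preceq\langle\tau\rangle^{-2},\qquad\|\Sigma\|_{L^\infty}\preceq\langle\tau\rangle^{-1}.\tag{5.4}
$$
We claim also that $\|\Sigma\|_{H^1}\preceq\langle\tau\rangle^{-1}$.

Use (2.2) and write $\rho g(q)=\int e^{iy\cdot q}d\sigma(y)$, with $\int\langle y\rangle\, d|\sigma|\preceq1$. A bump has $H^1$ norm $\preceq1$ at every scale. Differentiating the phase of a line costs $\tau|k|^{-1/2}$, which is locally square integrable. So the kernel of one line, multiplied by $\langle x\rangle$, has $L^2$ norm $\preceq\langle\tau\rangle\langle y\rangle$. The other two kernels contribute $\langle\tau\rangle^{-2}$.

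A derivative on the outer bumps is handled by the second bound in (5.4). A derivative on the outer phase is handled by the first bound and the factor $|k|^{1/2}$ in the two symbols. This proves the claim.

**Step 3: comparison.** If no $s_i$ lies between $t'$ and $s'$, then $\mathcal U(t',s')=\mathsf U(t',s')$. In this case $\mathcal M-\mathcal U\Sigma$ consists of the terms containing an error line, and of terms containing a factor of $\mathsf T^h-\mathsf T^r$.

For fixed outer frequency, such a factor restricts one line to a ball of radius $O(\mu)$. Putting that line in $L^2$ gives the bound $\mu\langle\tau\rangle^{-1}$.

On the set where some $s_i$ lies between $t'$ and $s'$, we estimate $\mathcal M$ and $\Sigma$ separately. The integral of $\langle\tau\rangle^{-2}$ over this set is $O(\log T)$. Since $\mu^2T=1$, we conclude that
$$
\iint\|\mathcal M-\mathcal U\Sigma\|_2\preceq\mu T,\qquad\iint\big(\|\mathcal M\|_\infty+\|\Sigma\|_{H^1}\big)\preceq T.
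$$

Insert these bounds in (5.3), and use (5.2), the group law and $\kappa^4T=1$. We obtain (5.1) with $m=\kappa^4\iint m_4\Sigma m_5$. ∎

## 6. The approximate solution: proof of Proposition 2.3

### 6.1. Choice of the phase and the residual

Take $L=K_0$, $a^{\rm in}=\chi(D/K_0)a(0)$, and $\mathfrak n=\chi^2(k/K_0)n$. Couple the equations for $b_0,\dots,b_N$ with
$$
\varpi=\epsilon^2\Gamma[\nu],\qquad\nu=\sum_{j\le N}\epsilon^j\nu_j.
$$
This is a finite system of ordinary differential equations for the coefficients of the polynomials $b_j$. It is triangular once $\varpi$ is given.

Suppose that $\int|k|^{1/2}|\nu|\le1+\int|k|^{1/2}n$ on some time interval. The inner frequencies in $\mathsf T^r$ have size $\rho\gtrsim\mu$. Differentiating (2.2) therefore gives (2.3), with both right-hand sides multiplied by a factor $O(K^C\epsilon^2/\mu)$. This factor is small because $\epsilon^2/\mu=\epsilon^{\delta/2}$. We also have $|\varpi|\preceq\epsilon^2$ for $|k|\lesssim K_0$.

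Proposition 2.2(i) now improves the assumed bound, since $\epsilon/\kappa=\epsilon^{\delta/4}$. By continuity, the system has a solution on $[0,T]$.

Write $\mathcal T(b)=\sum\lambda^ja_j$, and let $U_{\rm app}$ correspond to
$$
u_{\rm app}=\epsilon\sum_{j\le N}\epsilon^ja_j.
$$
Admissible operators are bounded by products of $L^\infty$ norms. We use hypercontractivity, a union bound over a polynomially fine net, and (2.4) for the time derivatives. Outside an event of probability $e^{-\epsilon^{-c}}$, this gives
$$
\big||D|^{1/4}b_j\big|_l+\big||D|^{1/4}a_j\big|_l\lesssim K_0^{C(j+l+1)}\kappa^{-j},\qquad l\le40s_0.\tag{6.1}
$$
The tail $a(0)-a^{\rm in}$ is smaller than any fixed power of $\epsilon$, with the same probability.

Set $\gamma=\epsilon^{\delta/5}$, so that $\epsilon\kappa^{-1}K^C\le\gamma$. By (6.1), a formal identity between our series holds for their truncations at $\lambda=\epsilon$, up to $O(\epsilon^{-C}\gamma^N)$.

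The two renormalization terms in (2.4) cancel to this accuracy, by the choice of $\varpi$. The operator $F$ is analytic, as shown in Section 7.1. Cauchy's estimate on the disc $|\lambda|\le\epsilon^{1/2}$ bounds its Taylor remainder by $\epsilon^{N/2-C}$. This proves (a) when $N$ is large. The bounds for $V$ and $B$ follow in the same way, since their homogeneous terms are observables by (8.1).

Since $a_0=e^{-i\Theta}a^{\rm in}$, the bound (6.1) also gives conclusion (i) of Theorem 1.1 for $U_{\rm app}$.

### 6.2. The Lagrangian flow

In this subsection $b=\sum_{j\le N}\epsilon^jb_j$. Let $h_b,\phi_b$ be the real fields associated with $b$, and put $\xi=\nabla|D|^{-1}h_b$. By (2.4),
$$
\partial_t\xi=\nabla\phi_b+\epsilon^2(\text{a cubic observable})+O(\epsilon^3K^C).
$$
Also $V=\epsilon\nabla\phi_b+O(\epsilon^2K^C)$. After the substitution $X=Y+\epsilon\xi(t,Y)$, Taylor expansion gives
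$$
\partial_tY=\big(\epsilon^2\mathcal O^{(2)}(b)+\epsilon^3\mathcal O^{(3)}(b)+O(\epsilon^4K^C)\big)(t,Y),\qquad Y(0)=\mathrm{id}.
$$
Here $\mathcal O^{(l)}$ is an $l$-linear observable, and the error is measured in $C^{6r_0}$. The error includes $V-V_{\rm app}$.

Let $\dot y(t)$ be the expectation of the first two terms. It does not depend on $x$. Then $Y-y$ is the flow of a field $W$.

Apply Proposition 2.2(ii), with hypercontractivity, a net, and Bernstein's inequality. With $\eta=\epsilon^2T^{1/2}K^C$, we obtain
$$
\|W(t)\|_{C^{6r_0}}\le\eta T^{-1/2},\qquad\Big\|\int_s^tW\,dt'\Big\|_{C^{6r_0}}\le\eta\Big(\frac{t-s}T\Big)^{1/2}.\tag{6.2}
$$

We now use a dyadic form of Young integration (compare [CG]). The jet $Z$ of $Y-y$, of order $5r_0+1$, solves an equation $\dot Z=\mathcal W(t,Z)$. While its derivatives remain bounded, $\mathcal W$ and $\nabla_Z\mathcal W$ satisfy the pointwise bounds in (6.2), up to a constant. Set
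$$
\mathsf H=\sup_{s<t}\frac{|Z(t)-Z(s)|}{((t-s)/T)^{1/2}},\qquad
\varrho(s,t)=Z(t)-Z(s)-\int_s^t\mathcal W(t',Z(s))\,dt'.
$$
If $s'$ is the midpoint of $[s,t]$, then
$$
|\varrho(s,t)-\varrho(s,s')-\varrho(s',t)|\lesssim\eta\mathsf H\,(t-s)/T.
$$
The same bound holds for $\varrho(s,t)$ itself when $t-s\le1$. Repeated bisection gives $\mathsf H\lesssim\eta+\eta\mathsf H\log T$. Hence $\mathsf H\lesssim\eta$, and the derivatives remain bounded by continuity. Time derivatives are estimated from the equation for $X$. This proves (b).

### 6.3. The linearized flow at low frequencies

Keep $\varpi$ fixed. Let $\sum\lambda^j\mathcal J_j(t)$ be the derivative of $\mathcal T(b(t))$ with respect to $a^{\rm in}$, the deterministic counterterms being held fixed.

Let $f$ be an independent Gaussian field with spectrum $\chi(k/K)$. Apply Proposition 2.2(i), with $L=K$, to the data $a^{\rm in}+zf$ for $0\le z\le1$. The iterates are polynomials in $z$, and their counterterms depend only on $z^2$. Thus $\mathcal J_jf$ is the coefficient of $z$ in $a_j$. It is bounded by the values at finitely many points $z$.

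Averaging in $f$ controls the Hilbert–Schmidt norm. Outside an event of the same small probability,
$$
\sup_{t\le T}\|\mathcal J_j(t)P_{\le K}\|\lesssim R^2K^{C(j+1)}\kappa^{-j}.
$$
Set $\mathcal J=\sum_{j\le N}\epsilon^j\mathcal J_jP_{\le K}$, expressed in the variables $(h,\phi)$. The first two bounds in (c) follow as in Section 6.1.

Equation (2.4) is Hamiltonian and $\mathcal T$ is symplectic. The formal series $\sum\lambda^j\mathcal J_j$ therefore has its symplectic adjoint as a left inverse. Its leading term is invertible, so this is also a right inverse.

Each $\mathcal J_j$ changes $|k|$ by only $O(K_0)$. The cutoff $P_{\le K}$ has no effect after applying $P_{\le K/2}$. Truncating the formal identity gives the last bound in (c).

### 6.4. The spectrum

We measure errors in $L^1(|k|^{1/2}dk)$. The spectra of the truncated series for $a$ and $b$ differ by $\preceq\epsilon$. The exceptional event is negligible, by hypercontractivity. Proposition 2.2 shows that the spectrum is
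$$
n+\epsilon^4\nu_4^*+O\big(K^C(\epsilon+\epsilon^{3\delta/2})\big).
$$

Write $\nu_4^*=2\iint_{[0,t]^2}I(s,s',k)\,ds\,ds'$, where
$$
I=\int|\mathsf T^h|^2\mathcal N\,e^{i(\Phi(s)-\Phi(s'))}\,dk_1dk_3.
$$
Let $I_0(\tau,k)$ be the corresponding integral over $\mathbb R^4$, with $\mathsf T$, $n$ and the phase $\tau\Omega$.

The proof of (5.4) bounds $I$ by $K^C\langle s-s'\rangle^{-2}$. It also bounds $I_0$ by $\langle\tau\rangle^{-2}\log^2(2+|\tau|)$. Here the dyadic sums converge because of the weights in (2.2) and the rapid decay of $n$. In particular $\mathcal K(n)$ is well defined, and
$$
\mathcal K(n)=2\int_{\mathbb R}I_0\,d\tau.
$$

Suppose $|s-s'|\le\epsilon^{-1/2}$. We can replace $I$ by $I_0(s-s')$ with an error $\preceq\epsilon^{3/2}$, as follows.

- Replacing $\mathsf T^h$ by $\mathsf T$ costs $\mu$.
- Removing $\varpi$ costs $\epsilon^2|s-s'|$.
- Replacing sums by integrals costs $R^{-1/8}$, since (2.2) gives $\mathsf T\in C^{1/8}$.

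For larger $|s-s'|$ we use the decay. It follows that $\nu_4^*=t\mathcal K(n)+O(K^C\epsilon^{1/2}T)$. Since $\epsilon^4T=\epsilon^\delta$, this proves (d). ∎

## 7. Treatment of the remainder: proof of Proposition 2.4

### 7.1. The Dirichlet–Neumann operator

Let $X$ be a diffeomorphism of $\mathbb T$. Parametrize the fluid by $(\alpha,z)\mapsto(X(\alpha),z+h(X(\alpha)))$, with $z<0$. The Dirichlet integral becomes $\int\mathsf A\nabla\Psi\cdot\nabla\Psi$. The matrix $\mathsf A(\alpha)$ is an analytic function of $\nabla X$ and $\nabla(h\circ X)$, equal to $I$ in the flat case.

Define $\tilde G(\psi\circ X)=\det(\nabla X)\,(G(h)\psi)\circ X$. Let $\mathsf Ef=\nabla_{\alpha,z}e^{z|D|}f$. Let $\Pi$ be the orthogonal projection onto the gradients of functions that vanish at $z=0$. Solving the elliptic problem gives
$$
\tilde G=\mathsf E^*\mathsf A\,\big(1+\Pi(\mathsf A-I)\big)^{-1}\mathsf E.\tag{7.1}
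$$
Here $\|\mathsf Ef\|=\||D|^{1/2}f\|$, and both $\mathsf E$ and $\Pi$ commute with $\partial_\alpha$.

Suppose $\|\mathsf A-I\|_\infty$ is small. Differentiating (7.1) and interpolating shows that the $l$-fold commutators of $\tilde G-|D|$ with $\partial_\alpha$ and $\partial_t$ are bounded from $H^{1/2}$ to $H^{-1/2}$ by $C_l|\mathsf A-I|_l$. These bounds are uniform in $R$. The corresponding bounds in other Sobolev spaces follow by duality and interpolation.

Taking $X=\mathrm{id}$, we see that $F$ is analytic. It and its first two derivatives satisfy tame estimates in the norms $|\cdot|_l$, with a fixed loss of derivatives and constants polynomial in $R$.

### 7.2. Wave action

Let $U$ be smooth, with $|U-U_{\rm app}|_{s_0}\le\epsilon^{M_0}$. The exponent $M_0$ is large in terms of $A_0$ and $C_1$. Let $X$ be the flow from Proposition 2.3(b).

The shape derivative formula [La] reads
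$$
d_hG(h)[\zeta]\phi=-G(h)(B\zeta)-\operatorname{div}(V\zeta).
$$
It holds also in infinite depth, since the variation of the harmonic extension has trace $-B\zeta$. For $v=(\zeta,\varphi)$ and $\psi=\varphi-B\zeta$, the equation $\partial_tv=F'(U)v$ therefore becomes
$$
\partial_t\zeta+\operatorname{div}(V\zeta)=G(h)\psi,\qquad\partial_t\psi+V\cdot\nabla\psi=-\mathfrak a\zeta,
$$
where $\mathfrak a=1+\partial_tB+V\cdot\nabla B$. This does not require $U$ to solve (1.1).

Set $\tilde\zeta=\det(\nabla X)\,\zeta\circ X$, $\tilde\psi=\psi\circ X$ and $\tilde{\mathfrak a}=\mathfrak a\circ X/\det\nabla X$. Then
$$
\partial_t\tilde\zeta=\tilde G\tilde\psi,\qquad\partial_t\tilde\psi=-\tilde{\mathfrak a}\tilde\zeta.\tag{7.2}
$$
Both $\mathsf A-I$ and $\tilde{\mathfrak a}-1$ are small in $C^{4r_0}$. Smooth solutions of (7.2) exist by the usual energy method, using the positive form $\langle(\tilde G+1)\tilde\psi,\tilde\psi\rangle+\langle\tilde{\mathfrak a}\tilde\zeta,\tilde\zeta\rangle$.

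Put $\Lambda=\max(|D|,1)^{1/2}$ and $z=\Lambda^{-1/2}\tilde\zeta+i\Lambda^{1/2}\tilde\psi$.

**Lemma 7.1.** *For $0\le s\le t\le T$ we have $\|z(t)\|_{L^2}\le\epsilon^{-C}\|z(s)\|_{L^2}$, where $C$ depends only on $A_0$.*

*Proof.* **Step 1: decoupling.** Up to a bounded term involving only frequencies at most $1$,
$$
i\partial_tz=\mathsf Pz+\mathsf Q\bar z.
$$
The real symmetric operators $\mathsf P,\mathsf Q$ are given by
$$
\mathsf P+\mathsf Q=\Lambda^{1/2}\tilde{\mathfrak a}\Lambda^{1/2},\qquad\mathsf P-\mathsf Q=\Lambda^{-1/2}(\tilde G+\Lambda^2-|D|)\Lambda^{-1/2}.
$$

Let $\Pi_i$ be the spectral projection of $\Lambda$ onto $[2^i,2^{i+1})$. For $\beta\in\{0,1\}$ and $0\le l\le r_0$, let $\mathcal B(\beta,l)$ be the Banach space of operators satisfying
$$
\|\Pi_i(\partial_t^jS)\Pi_{i'}\|\le C\langle i-i'\rangle^{-2}\,2^{-(r_0+3)|i-i'|}\,2^{\beta\max(i,i')-l\min(i,i')},\qquad j\le r_0+1-l.
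$$
Summing over the intermediate index shows that products add the indices $\beta$ and $l$, within the stated ranges. Also $\partial_t$ maps $\mathcal B(0,l)$ to $\mathcal B(1,l+1)$ for $l<r_0$.

The equation $\Lambda S+S\Lambda=S'$ has the solution $\int_0^\infty e^{-\sigma\Lambda}S'e^{-\sigma\Lambda}d\sigma$. This defines a bounded map from $\mathcal B(1,l)$ to $\mathcal B(0,l)$. By Section 7.1, $\mathsf P-\Lambda$ and $\mathsf Q$ are small in $\mathcal B(1,0)$.

Starting from $S_{-1}=0$, solve successively
$$
\mathsf PS_l+S_l\mathsf P+S_l\mathsf QS_l+\mathsf Q=i\partial_tS_{l-1},\qquad0\le l\le r_0.
$$
The contraction principle, applied to the difference of consecutive equations, gives a solution with $S_l-S_{l-1}$ small in $\mathcal B(0,l)$. Thus $S=S_{r_0}$ satisfies
$$
i\partial_tS=\mathsf PS+S\mathsf P+S\mathsf QS+\mathsf Q
$$
up to an operator which gains $\Lambda^{-r_0}$ on either side.

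Set $\tilde z=z-S\bar z$, $\mathsf C=\mathsf P+S\mathsf Q$ and $\mathsf M=1-SS^*$. Up to such smoothing operators, direct differentiation gives
$$
i\partial_t\tilde z=\mathsf C\tilde z,\qquad i\partial_t\mathsf M=\mathsf C\mathsf M-\mathsf M\mathsf C^*.
$$
The wave action $\mathcal A=\langle\mathsf M^{-1}\tilde z,\tilde z\rangle$ is comparable to $\|z\|^2$. Consequently
$$
|\partial_t\mathcal A|\lesssim\|\Lambda^{-r_0}z\|\,\|z\|\lesssim\big(\|P_{\le K/2}v\|+\epsilon^9\|z\|\big)\|z\|.\tag{7.3}
$$
The last step uses $K^{2-r_0/2}\le\epsilon^9$, and the boundedness in Sobolev spaces of composition with $X$ and multiplication by $B$.

**Step 2: low frequencies.** The means of $v$ decouple and grow at most linearly. The linearized flow preserves the symplectic form. Proposition 2.3(c) and the closeness of $U$ to $U_{\rm app}$ therefore give
$$
\|\partial_t(\mathcal J^\dagger v)\|\le\epsilon^{C_1+20}\|z\|,
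$$
provided that $M_0$ and $M$ are large. Applying $P_{\le K/2}\mathcal J(t)$, we find
$$
\|P_{\le K/2}v(t)\|\lesssim\epsilon^{-C}\|z(s)\|+\epsilon^9\sup_{[s,T]}\|z\|.
$$
Insert this in (7.3) and integrate. Since $\epsilon^9T\ll1$, the supremum can be absorbed. ∎

### 7.3. Tame estimates

Let $\mathcal P(U)=(\partial_tU-F(U),\,U(0)-U_{\rm in})$. We claim that, for $U$ as above and $l\le25s_0$,
$$
|\mathcal P'(U)^{-1}f|_l\le Q\big(|f|_{l+s_0}+(1+|U|_{l+s_0})|f|_{s_0}\big),\qquad Q=\epsilon^{-C}.\tag{7.4}
$$
The exponent $C$ does not depend on $M$ or $N$. We enlarge it as needed.

First, $X$ satisfies tame estimates. Its spatial derivative of order $l$ solves the variational equation, whose fundamental matrix $\nabla X(t)\nabla X(s)^{-1}$ is bounded. The forcing contains only lower derivatives of $X$. Induction and interpolation give
$$
|X-\mathrm{id}|_l\le Q(1+|V|_l).
$$
The standard tame estimates for products, inverses and compositions [Ham] then apply to $\mathsf A$, $\tilde{\mathfrak a}$ and the change of unknowns.

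Next, commute $\partial_\alpha^l$ with the forced equation for $z$. Its generator has order $1/2$. Lemma 7.1, Duhamel's formula, Section 7.1 and interpolation give
$$
\|z\|_{H^l}\le Q\Big(\|\tilde f\|_{H^l}+\|z\|_{H^{l-1/2}}+|(\mathsf A,\tilde{\mathfrak a})|_{l+1}\|z\|_{H^{1/2}}\Big).
$$
All norms include a supremum in time, and $\tilde f$ comprises the transformed forcing and initial value.

Absorb the middle term by interpolation between $H^l$ and $L^2$, at a polynomial cost. Bound the last factor by the case $l=1$. Time derivatives follow from the equation, and Sobolev embedding gives (7.4).

### 7.4. The iteration

Let $\mathcal S_\varrho$ be smoothing operators in $(t,x)$ which preserve zero spatial mean. Set $\varrho_i=\varrho_0^{(3/2)^i}$, with $\varrho_0=Q^6\epsilon^{-M_0-1}$. Starting from $U_0=U_{\rm app}$, define
$$
v_i=-\mathcal P'(U_i)^{-1}\mathcal P(U_i),\qquad U_{i+1}=U_i+\mathcal S_{\varrho_i}v_i.
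$$
Put $l=19s_0+10$, $E_i=|\mathcal P(U_i)|_{2s_0}$ and $B_i=1+|U_i|_{l+2s_0}$.

As long as $|U_i-U_0|_{3s_0}\le\epsilon^{M_0}$, (7.4) gives $|v_i|_{s_0}\le Q^2E_i$ and $|v_i|_l\le Q^3B_i$. Taylor's formula and the smoothing inequalities yield
$$
B_{i+1}\le\varrho_i^{2s_0+1}B_i,\qquad E_{i+1}\le\varrho_i^{4s_0+1}E_i^2+\varrho_i^{3s_0+1-l}B_i.
$$
Choose $M$ so large that $E_0\le\varrho_0^{-8s_0-4}$. By induction,
$$
B_i\le\varrho_i^{4s_0+2},\qquad E_i\le\varrho_i^{-8s_0-4},\qquad|U_{i+1}-U_i|_{3s_0}\le\varrho_i^{-1}.
$$
The iteration stays in the required ball and converges to a solution of $\mathcal P(U)=0$. ∎

## 8. Normal forms and proof of Proposition 2.1

Applying $G(h)$ to the trace of $e^{z|D|}f$ gives the identity of Taylor series
$$
G(h)=\Big(|D|-\sum_{l\ge1}\operatorname{div}\frac{h^l}{l!}\nabla|D|^{l-1}\Big)\Big(1+\sum_{l\ge1}\frac{h^l}{l!}|D|^l\Big)^{-1}.\tag{8.1}
$$
Each term of positive degree in $h$ has a derivative at both ends. Since $h$ contributes $|k|^{1/4}$ and $\phi$ contributes $|k|^{-1/4}$, every $H_d$ with $d\ge3$ is admissible.

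The *reduced symbol* of a form is its symbol divided by $\prod|k_j|^{1/4}$. Admissibility is preserved by Poisson brackets, because the contracted frequency $q$ contributes only the factor $|q|^{1/2}$.

We localize the frequencies dyadically. There are only logarithmically many relevant boxes on the lattice. On each box we use all frequencies except a largest one as coordinates. A function with bounded scaled derivatives in these coordinates is, by Fourier series, an absolutely convergent sum of products of bumps.

**The cubic terms.** Up to constants and signs, the reduced symbol of $H_3$ is
$$
\frac{k_2\cdot k_3+|k_2||k_3|}{(|k_2||k_3|)^{1/2}}=\frac{|k_1|^2-(|k_2|-|k_3|)^2}{2(|k_2||k_3|)^{1/2}},\qquad k_1+k_2+k_3=0.
$$
Together with its scaled derivatives, it is $O((Lk_{\min})^{1/2})$.

All cubic divisors are $\gtrsim k_{\min}^{1/2}$, because $\sqrt x+\sqrt y-\sqrt{x+y}\gtrsim\sqrt{\min(x,y)}$. Their reciprocals have scaled derivatives $O(k_{\min}^{-1/2})$. Hence the solution $\mathsf S_3$ of $\{H_2,\mathsf S_3\}=-H_3$ is admissible.

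**The quartic terms.** The new quartic term is $H_4'=H_4+\frac12\{H_3,\mathsf S_3\}$. The reduced symbol of $H_4$ is a multiple of
$$
(|k_3||k_4|)^{1/2}\big(|k_3+k_1|+|k_3+k_2|-|k_3|-|k_4|\big),\qquad k_1+\dots+k_4=0.\tag{8.2}
$$
In a term of $\{H_3,\mathsf S_3\}$, let $k',k''$ be the free legs of $H_3$. The reduced symbol is a sum of products of bumps with total coefficient
$$
O\big(L|q|^{1/2}\min(|q|,|k'|,|k''|)^{1/2}\big).\tag{8.3}
$$
Define $Z_4$ as the part of $H_4'$ with two legs of each sign. Then (8.2) and (8.3) give (2.2).

Let $\rho_2$ be the second smallest of the four frequency sizes. On each box, the reduced symbol of $H_4'$ has Wiener norm $O(L^C\rho_2^{1/2})$. We check the two contributions.

- In (8.3), either $k'$ or $k''$ is one of the two smallest frequencies, or $|q|\lesssim\rho_2$.
- In (8.2), either $k_3$ or $k_4$ is one of the two smallest, or the last factor has Wiener norm $O(\rho_2)$, by the mean value theorem.

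For the sign patterns outside $Z_4$, subadditivity of the square root bounds the divisor from below by $c\rho_2^{1/2}$. Its reciprocal has scaled derivatives $O(\rho_2^{-1/2})$.

To see the latter, suppose first that the two large frequencies have opposite signs and are much larger than $\rho_2$. Their contribution to the divisor, with its scaled derivatives, is then $O(\rho_2^{1/2})$. In every other case the divisor is comparable to the square root of the largest frequency.

Thus the solution $\mathsf S_4$ of $\{H_2,\mathsf S_4\}=Z_4-H_4'$ is admissible.

Let $\mathcal T$ be the composition of the formal time-one flows of $\lambda\mathsf S_3$ and $\lambda^2\mathsf S_4$. In the Lie series for the Hamiltonian, replace the brackets with $H_2$ using the two equations just solved. Every remaining term of degree at least three is an iterated bracket of admissible forms. The same holds for the nonlinear terms of $\mathcal T$ and $\mathcal T^{-1}$. This proves Proposition 2.1 and completes the proof of Theorem 1.1. ∎
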